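\documentclass[12pt]{article}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Risk}{\mathcal{R}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\head}[1]{\vspace{6pt}\noindent\textit{#1}}
\allowdisplaybreaks

\title{Oracle-Efficient Square-Root Regret in Contextual Bandits with Adversarial Losses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a $K$-armed contextual bandit in which the contexts are i.i.d., the losses change arbitrarily over $T$ rounds, and a class of $N$ policies is accessible only through an empirical risk minimization oracle. Exponential weighting has regret $O(\sqrt{KT\log N})$, but it enumerates the class. The oracle-efficient procedures of \cite{SLKS16} and \cite{BHSS23} have regret of order $T^{2/3}$ and must sample from the context distribution. We give an oracle-efficient procedure with expected regret $O(\sqrt{KT\log N}\,\log T)$, which is optimal up to logarithmic factors. Given $T$ unlabeled contexts, the bound holds against adaptively chosen losses. If the losses do not react to the past, no unlabeled contexts and no knowledge of their distribution are needed. The result also extends to smoothed adversarial contexts. The construction resembles the infinite-dimensional targeting step of \cite{LSLC17}: the size of a random perturbation is fitted by convex risk minimization, so that a score equation holds separately at every sampled context and action.
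\end{abstract}

\section{Introduction}\label{sec:intro}
Consider a learner who, in each of $T$ rounds, sees a context, chooses one of $K$ actions, and observes the loss of that action alone. The contexts might be the covariates of successive patients, and the actions their treatments. Suppose that the population of contexts is stable, but that the way losses depend on contexts and actions may change arbitrarily over time. The learner wishes to do nearly as well as the best of $N$ policies. Because $N$ is typically exponentially large, the learner may reach the policies only by calling a routine for empirical risk minimization (ERM), referred to as the oracle.

The statistical side of this problem is well understood. The Exp4 algorithm has regret $O(\sqrt{KT\log N})$ \citep{ACFS02}, and this cannot be improved by more than a factor $\sqrt{\log K}$ in the worst case, even for i.i.d.\ data \citep{ADKLS12}. When contexts and losses are jointly i.i.d., the rate is attainable, up to logarithms, with polynomially many oracle calls \citep{Dudik11,Agarwal14}. When both are adversarial, oracle-efficient learning is impossible in general \citep{HK16}.

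For the intermediate model considered here, \cite{RS16} obtained an oracle-efficient rate of $T^{3/4}$. \cite{SLKS16} improved it to $(KT)^{2/3}(\log N)^{1/3}$ and left open whether $\sqrt T$ is attainable. The best bound of which we are aware is $T^{2/3}(K\log N)^{1/3}$, due to \cite{BHSS23}. All three procedures draw unlabeled samples from the context distribution. Without such samples, \cite{WSS24} obtained the rate $T^{4/5}$.

In this work, we show that the square-root rate is attainable. Our procedure makes polynomially many oracle calls and has expected regret
\[
O\big(\sqrt{KT\log N}\,\log T\big)
\]
for every finite policy class, with no model for the losses. Against an adaptive adversary it uses $T$ unlabeled contexts. When the losses do not react to the past, it uses none.

The main idea has an analogue in causal inference. To obtain sequentially doubly robust estimators, \cite{LSLC17} replaced the scalar fluctuation of targeted minimum loss-based estimation by a function-valued one. Minimizing a risk over that function makes a score equation hold conditionally on each history, instead of only on average. We treat the scale of the random perturbation in an online learner in the same way. The resulting score equations control the remainder that importance weighting creates at each context.

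Square-root regret has also been obtained under additional structure. \cite{FR20} assume a correctly specified regression model, and \cite{NO20} and \cite{LWZ23} assume linear losses. Recently, \cite{LT26} and \cite{Zhang26} determined the minimax regret of adversarial tabular Markov decision processes with unknown transitions, up to logarithms. That model includes bandits with finitely many i.i.d.\ contexts, but the regret and running time there grow with the number of contexts. Our bounds do not depend on the context space.

Section~\ref{sec:obj} sets out the problem, and Section~\ref{sec:existing} reviews related methods, including those on which we build. Section~\ref{sec:template} turns any convex potential into a bandit procedure and identifies the quantity that governs its regret. Section~\ref{sec:new} constructs the targeted potential. The regret guarantees appear in Section~\ref{sec:main}, and their limitations are discussed in Section~\ref{sec:disc}. Appendix~\ref{app:proofs} contains the remaining proofs, and Appendix~\ref{app:comp} treats computation.

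\section{Notation, conditions and objective}\label{sec:obj}
\noindent\textit{Protocol and regret.} Let $\F$ be a class of $N$ measurable maps from a context space $\mathcal X$ to $[K]\equiv\{1,\ldots,K\}$, and suppose that $K,N,T\ge2$. In round $t$, the environment generates a context $x_t\in\mathcal X$ and a loss vector $\ell_t\in[0,1]^K$. The learner sees $x_t$, chooses $a_t\in[K]$, and observes $\ell_t(a_t)$. Formally, $(x_t,\ell_t)$ is a measurable function of the history $(x_s,\ell_s,a_s)_{s<t}$ and of a random seed $S_t$. The seeds are independent of one another and of the learner's randomization. The regret is
\[
\Reg_T\equiv\sum_{t=1}^T\ell_t(a_t)-\min_{f\in\F}\sum_{t=1}^T\ell_t(f(x_t)).
\]
We write $\Ind_{x,a}\in\mathbb R^{\F}$ for the vector whose $f$-th coordinate is $\Ind\{f(x)=a\}$. The norm $\norm{\cdot}$ is Euclidean, and $\lesssim$ hides only universal constants.

\head{Oracle efficiency.} Given finitely many pairs $(x_j,c_j)\in\mathcal X\times\mathbb R^K$, the ERM oracle returns a minimizer over $\F$ of $\sum_jc_j(f(x_j))$, which can be evaluated at the $x_j$. Shifting and rescaling the costs shows that an oracle for costs in $[0,1]$ suffices.
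\begin{definition}
A procedure is \textit{oracle-efficient} if it accesses $\F$ only through the oracle and the value of $\log N$, and if its numbers of oracle calls, arithmetic operations and random draws are polynomial in $T$, $K$ and $\log N$.
\end{definition}

\head{Conditions on the environment.} Each of the following conditions refers to a distribution $\mu$ on $\mathcal X$ that is unknown to the learner.
\begin{itemize}
\item[BR)] (Bounded ratio.) For a known $\kappa\ge1$, every $t$ and every history, the law of $x_t$ is at most $\kappa\mu$.
\item[US)] (Unlabeled sample.) Before play, the learner receives $n=\lceil\kappa T\rceil$ independent draws $z_1,\ldots,z_n$ from $\mu$, independent of the seeds.
\item[IR)] (Independent rounds.) Each pair $(x_t,\ell_t)$ is a function of $S_t$ alone, and $x_t\sim\mu$.
\end{itemize}
When $\kappa=1$, BR says that the contexts are i.i.d. Then BR and US describe the model of \cite{RS16} and \cite{SLKS16}, with $\ell_t$ allowed to depend on $x_t$ and on the whole history. When $\kappa>1$, BR describes a smoothed adversary. Under IR, the conditional law of $\ell_t$ given $x_t$ is arbitrary and may differ in every round, but it is fixed before play.

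Our objective is an oracle-efficient procedure with square-root regret under BR and US, and also under IR alone.

\section{Overview of related learning procedures}\label{sec:existing}
\noindent\textit{Perturbations and relaxations.} Following the perturbed leader \citep{KV05} adds noise to the cumulative losses and calls the oracle. It can be analyzed through the expected perturbed optimum, which is a convex potential \citep{ALT15}. Under full information, placing the noise on unlabeled contexts gives sublinear regret against smoothed adversaries \citep{BDGR22,HHSY22}. The latter work uses a Poisson number of fictitious observations, as we will.

With bandit feedback, the noise must mask importance-weighted losses. The relaxations of \cite{RS16}, \cite{SLKS16} and \cite{BHSS23} explore uniformly at some rate $g$ and calibrate a single noise scale to the largest possible weight, $K/g$. The best resulting bound has the form $gT+\sqrt{KT\log N/g}$, which is of order $T^{2/3}$ at its minimum.

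\head{Barriers and loss estimates.} For i.i.d.\ data, \cite{Agarwal14} control the importance weights by minimizing a potential that contains a logarithmic barrier. We also use a logarithmic barrier, but apply it to the size of the noise. Deriving the sampling probabilities and the loss estimates together from a potential is in the spirit of \cite{LS20}. We shrink the importance weights by the implicit exploration device of \cite{Neu15}.

\head{Infinite-dimensional targeting.} \cite{LSLC17} update a regression along a family indexed by a function $\epsilon$ of the history, and fit $\epsilon$ by risk minimization. Two features of their analysis have parallels here. First, the risk minimizer solves a score equation at each history. Second, an excess risk bounds the squared size of a subsequent update, so that refitting changes little. Lemmas~\ref{lem:expansion} and~\ref{lem:refit} are our counterparts of these two facts. Our risk is different from theirs, and both lemmas are proved from scratch.

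\head{Reusing a sample.} The information in a selection bounds the bias that the selection creates \citep{RZ16}. A sample can also be reused adaptively if the outputs depend weakly on each of its points \citep{DFHPRR15}, and weak dependence on average suffices \citep{FS18}. We use an inequality of the first kind in Lemma~\ref{lem:expansion}, and a Hellinger version of the second principle in Theorem~\ref{thm:fresh}.

\section{General template for achieving square-root regret}\label{sec:template}
The learner will maintain a vector $G\in\mathbb R^\F$, equal to minus the estimated cumulative losses of the policies. It is stored as a linear combination of the vectors $\Ind_{x_t,a_t}$.
\begin{definition}
A \textit{potential of range $B$} is a convex, coordinatewise nondecreasing function $\Phi:\mathbb R^\F\to\mathbb R$ such that $\Phi(G+c)=\Phi(G)+c$ for constants $c$, and
\[
\max_fG(f)\le\Phi(G)\le\max_fG(f)+B .
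\]
\end{definition}
Fix $G$ and a context $x$. Charging an amount $y\ge0$ to action $a$ at $x$ lowers the potential by
\[
\phi_a(y)\equiv\Phi(G)-\Phi(G-y\Ind_{x,a}).
\]
This function is concave and nondecreasing, with $\phi_a(0)=0$. Any subgradient $Q$ of $\Phi$ at $G$ is a probability vector on $\F$, and $\phi_a(y)\le yQ\{f:f(x)=a\}$. Hence
\begin{equation}\label{eq:slopes}
\sum_{a=1}^K\frac{\phi_a(y_a)}{y_a}\le1\qquad\text{for all }y_1,\ldots,y_K>0 .
\end{equation}

For each action, we select at random a dyadic importance weight at which $\phi_a$ is of constant order. Let $L\equiv\lceil\log_2T\rceil$ and $Y\equiv2^L$. Fix a continuously differentiable $\alpha:\mathbb R\to[0,\pi/2]$ that equals $0$ on $(-\infty,2]$, equals $\pi/2$ on $[4,\infty)$, and satisfies $|\alpha'|\le2$. Cubic interpolation gives one. For $l=1,\ldots,L$, let $\alpha_{a,l}\equiv\alpha(\phi_a(2^l))$ and
\[
\tau_{a,l}\equiv\sin\alpha_{a,l}\prod_{r<l}\cos\alpha_{a,r},\qquad\theta_{a,l}\equiv\tau_{a,l}^2 .
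\]
Because $\sum_{r\le l}\theta_{a,r}=1-\prod_{r\le l}\cos^2\alpha_{a,r}$ and $\phi_a(2y)\le2\phi_a(y)\le 2y$, we have $\sum_l\theta_{a,l}\le1$ and
\begin{equation}\label{eq:theta}
\theta_{a,l}>0\ \Longrightarrow\ 2<\phi_a(2^l)<8,\qquad\quad
\phi_a(2^l)\ge4\ \Longrightarrow\ \sum_{r\le l}\theta_{a,r}=1 .
\end{equation}
Define
\[
w_a\equiv\sum_{l=1}^L\theta_{a,l}\frac{\phi_a(2^l)}{2^l},\qquad\Delta(G,x)\equiv1-\sum_{a=1}^Kw_a .
\]
By (\ref{eq:slopes}), $\Delta(G,x)\in[0,1]$. We call it the \textit{deficit}. Finally, define nonnegative masses on the set of outcomes $([K]\times[L]\times\{0,1\})\cup\{\emptyset\}$ by
\begin{equation}\label{eq:mass}
m(a,l,1)\equiv\frac{\theta_{a,l}}{2^l},\qquad
m(a,l,0)\equiv\frac{\theta_{a,l}\{\phi_a(2^l)-1\}}{2^l},\qquad
m(\emptyset)\equiv\Delta^2 .
\end{equation}
Their total is $Z\equiv1-\Delta+\Delta^2\in[3/4,1]$. Let $\nu_{G,x}\equiv m/Z$.

\begin{algo}[Bandit learning from a potential]\label{alg:main}
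Fix $\gamma>0$ and set $G_0\equiv0$. For $t=1,\ldots,T$:
\begin{enumerate}
\item Observe $x_t$ and draw an outcome $\omega_t$ from $\nu_{G_{t-1},x_t}$.
\item If $\omega_t=(a,l,e)$, play $a_t=a$. If $\omega_t=\emptyset$, play $a_t=1$.
\item If $\omega_t=(a,l,1)$, set $\hat\ell_t(a)=2^l\ell_t(a)/(1+\gamma2^l)$ and set the other entries of $\hat\ell_t$ to zero. For any other outcome, set $\hat\ell_t=0$.
\item Set $G_t=G_{t-1}-\hat\ell_t(a_t)\Ind_{x_t,a_t}$.
\end{enumerate}
\end{algo}

\begin{theorem}[Regret in terms of range and deficit]\label{thm:template}
If Algorithm~\ref{alg:main} is run with a potential of range $B$, possibly drawn at random before play, then
\[
\E[\Reg_T]\le B+\frac{\log N}{\gamma}+11\gamma KT+\frac43\sum_{t=1}^T\E[\Delta(G_{t-1},x_t)] .
\]
\end{theorem}
We therefore need a computable potential whose range is of order $\sqrt T$ and whose expected deficit is of order $1/\sqrt T$.

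\begin{remark}\label{rem:design}
Simpler sampling rules would also satisfy Theorem~\ref{thm:template}. Rule (\ref{eq:mass}) has two further properties that will let us reuse one unlabeled sample in every round. Given the seeds, $G_t$ depends on $\Phi$ only through the discrete outcomes $\omega_1,\ldots,\omega_t$. Also, the square roots of the outcome probabilities are smooth functions of the values $\phi_a(2^l)$.
\end{remark}

\section{A targeted perturbation procedure}\label{sec:new}
Fix contexts $z_1,\ldots,z_n$, weights $u_1,\ldots,u_n\in[0,1]$, and $\eta>0$. In this section $n$ is arbitrary, and nothing is assumed about how the $z_i$ were generated. Let
\[
M\equiv2L+3,\qquad b\equiv\log(1+Y),\qquad\delta\equiv\eta KMb,\qquad
\rho_k\equiv\frac{2^k\eta}{4Y}\quad(k=0,\ldots,M-1).
\]
Note that $b\ge1$ and that the rates $\rho_k$ run from $\eta/(4Y)$ to $\eta Y$. Let $V_{i,a,k}$ be independent Poisson variables with means $\rho_k$, and let $\xi_{i,a,k}\equiv\rho_k-V_{i,a,k}$. For $\epsilon\in[0,Y]^{nKM}$, define the risk
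\begin{equation}\label{eq:risk}
\Risk(G,\epsilon)\equiv\E_\xi\Big[\max_{f\in\F}\Big\{G(f)+\sum_{i,a,k}\epsilon_{i,a,k}\,\xi_{i,a,k}\,\Ind_{z_i,a}(f)\Big\}\Big]
+\eta\sum_{i,a,k}u_i^2\,c(\epsilon_{i,a,k}),
\end{equation}
where $c(s)\equiv\log\{(1+Y)/(1+s)\}\in[0,b]$. Thus $V_{i,a,k}$ counts fictitious losses of size $\epsilon_{i,a,k}$ charged to action $a$ at $z_i$. The first term favors small perturbations, and the second favors large ones. The \textit{targeted potential} is
\begin{equation}\label{eq:Phi}
\Phi(G)\equiv\min_{\epsilon\in[0,Y]^{nKM}}\Risk(G,\epsilon).
\end{equation}

This is a potential of range $n\delta$. Indeed, $\Risk$ is jointly convex, so $\Phi$ is convex. Monotonicity and the translation property are inherited from the maximum. Jensen's inequality gives $\Phi(G)\ge\max_fG(f)$, and the choice $\epsilon=0$ gives $\Phi(G)\le\max_fG(f)+n\delta$.

Each coordinate of $\epsilon$ has its own score equation. Together, these equations yield the following bound, in which $\phi_{i,a}$ denotes the function $\phi_a$ at the context $z_i$.
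\begin{lemma}[First-order expansion of $\Phi$]\label{lem:expansion}
For every $G$, there are numbers $p_{i,a},I_{i,a}\ge0$, with $\sum_ap_{i,a}=1$ for each $i$ and $\sum_{i,a}I_{i,a}\le2\log N$, such that
\[
\frac{\phi_{i,a}(y)}{y}\ge p_{i,a}-\frac1Y-\frac{32}{\eta}\,(y\,p_{i,a})\,I_{i,a}
\]
whenever $u_i\ge1/2$ and $1\le y\le Y$.
\end{lemma}
The main remainder is a product of two quantities attached to the same context and action. The first, $yp_{i,a}$, stays bounded when $y$ is an importance weight of the right order, however rare the action. The second measures how strongly the perturbed leader responds to the noise at $(z_i,a)$, and its sum over the whole sample is at most $2\log N$.

\begin{theorem}[The deficit is small on the sample]\label{thm:sample}
For every $G$,
\[
\sum_{i\,:\,u_i\ge1/2}\Delta(G,z_i)\le\frac{2048\log N}{\eta}+\frac{16nK}{Y}.
\]
\end{theorem}

To pass from the sample to a new context, we need to know that no single $z_i$ has much influence. We measure influence by differentiating with respect to $u=(u_1,\ldots,u_n)$, and write $\partial_i\equiv\partial/\partial u_i$.
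\begin{lemma}[Bounding influence by an excess risk]\label{lem:refit}
Fix $G$, any $x\in\mathcal X$, an action $a$ and $y\ge0$. As a function of $u$, $\phi_a(y)$ is continuous on $[0,1]^n$ and continuously differentiable on $(0,1]^n$. On the latter set,
\[
\max_i|\partial_i\phi_a(y)|\le2\delta,\qquad\sum_{i}\{\partial_i\phi_a(y)\}^2\le12\,\delta\,\phi_a(y).
\]
\end{lemma}

\section{Explicit guarantees for the targeted procedure}\label{sec:main}
The \textit{targeted procedure} draws $u_1,\ldots,u_n$ independently and uniformly from $[0,1]$, once, before play. It then runs Algorithm~\ref{alg:main} with the potential (\ref{eq:Phi}) built on the unlabeled sample, and with
\[
\eta\equiv\frac1n\sqrt{\frac{\kappa T\log N}{KMb}},\qquad\gamma\equiv\sqrt{\frac{\log N}{KT}} .
\]

\begin{theorem}[Square-root regret against adaptive losses]\label{thm:main}
Under BR and US, the targeted procedure satisfies
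\[
\E[\Reg_T]\lesssim\sqrt{\kappa KT\log N}\,\log T .
\]
An oracle-efficient procedure satisfies the same bound.
\end{theorem}
\begin{proof}
If $\kappa K\log N>T$, then playing a fixed action satisfies the bound, as does any other procedure. So suppose that $\kappa K\log N\le T$. Theorem~\ref{thm:template} and Theorem~\ref{thm:fresh} below give
\[
\E[\Reg_T]\lesssim n\delta+\sqrt{KT\log N}+\frac{\kappa T\log N}{\eta n}+\kappa K+\kappa T\delta .
\]
By the choice of $\eta$, the first and third terms both equal $\sqrt{\kappa KTMb\log N}$, and $Mb\lesssim\log^2T$. Moreover, $\kappa T\delta\le n\delta$ and $\kappa K\le\sqrt{\kappa KT/\log N}$. This proves the bound. Appendix~\ref{app:comp} shows that approximating $\Phi$ with polynomially many oracle calls adds at most a constant to the expected regret.
\end{proof}

\begin{theorem}[Square-root regret without unlabeled contexts]\label{thm:unknown}
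Under IR alone, there is an oracle-efficient procedure with
\[
\E[\Reg_T]\lesssim\sqrt{KT\log N}\,\log T .
\]
\end{theorem}
\begin{proof}
Play arbitrarily in the first two rounds. For each $j\ge1$ with $2^j<T$, run a new copy of the procedure of Theorem~\ref{thm:main} on rounds $2^j+1,\ldots,2^{j+1}$, with horizon $2^j$, $\kappa=1$, and unlabeled sample $x_1,\ldots,x_{2^j}$. For the analysis, complete the last block with i.i.d.\ contexts and zero losses. By IR, conditions BR and US hold within each block. The total regret is at most $2$ plus the sum of the regrets of the blocks, and the bounds of Theorem~\ref{thm:main} sum geometrically.
\end{proof}

It remains to bound the deficit at the contexts that actually arrive. This does not follow from Theorem~\ref{thm:sample} by symmetry alone, because $G_{t-1}$ depends on the unlabeled sample. The next result shows that the dependence costs only a term of order $\delta$.
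\begin{theorem}[The deficit is small at a new context]\label{thm:fresh}
Under BR and US, the targeted procedure satisfies, for every $t\le T$,
\[
\E[\Delta(G_{t-1},x_t)]\lesssim\kappa\left(\frac{\log N}{\eta n}+\frac KT+\delta\right).
\]
\end{theorem}

\begin{remark}[Rate optimality]
For $N\ge K$ and sufficiently large $T$, \cite{ADKLS12} show that every procedure has regret of order at least $\sqrt{KT\log N/\log K}$ on some i.i.d.\ problem with at most $N$ policies and a known context distribution. Theorem~\ref{thm:main} with $\kappa=1$ and Theorem~\ref{thm:unknown} are therefore optimal up to a factor $\sqrt{\log K}\log T$, even among procedures with unlimited computation. We do not claim that the dependence on $\kappa$ is optimal.
\end{remark}

\begin{remark}[Contexts in random order]
If the law of $x_t$ is at most $\kappa_t\mu$ for deterministic $\kappa_t$, then the proof of Theorem~\ref{thm:fresh} gives the factor $\kappa_t$ in round $t$. Theorem~\ref{thm:main} then holds with $\kappa$ equal to the average of the $\kappa_t$. For example, suppose that a known list of $T$ contexts is presented in uniformly random order. Taking $\mu$ uniform on the list gives $\kappa_t=T/(T-t+1)$, and so $\kappa\le1+\log T$.
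\end{remark}

\section{Discussion}\label{sec:disc}
We have shown that, for i.i.d.\ contexts and adversarial losses, restricting the learner to an ERM oracle costs at most logarithmic factors in regret. The improvement comes from fitting the perturbation separately at each sampled context and action. The score equations of the fit control the deficit on the sample, and its excess risk controls the cost of reusing that sample.

The procedure is efficient only in the theoretical sense. The polynomial in Appendix~\ref{app:comp} has high degree, and we report no simulations. The earlier $T^{2/3}$ procedures use only $O(K)$ oracle calls per round, and it would be useful to know how few calls suffice for the square-root rate.

Two neighboring settings are not covered. One is a context sequence that is known in advance but arbitrarily ordered, to which the $T^{2/3}$ bound of \cite{SLKS16} also applies. The other is a learner with no unlabeled sample who faces losses that react to earlier contexts. There the environment sees the sample used in the proof of Theorem~\ref{thm:unknown}, and our argument does not apply.

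\appendix
\section{Proofs}\label{app:proofs}
We use the following consequence of Jensen's inequality twice. If random variables $X_f$ satisfy $\E[e^{X_f}]\le1$ for every $f\in\F$, then
\begin{equation}\label{eq:maximal}
\E\big[\max_fX_f\big]\le\log\sum_f\E[e^{X_f}]\le\log N .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
Let $\E_t$ denote expectation given $\Phi$, all earlier rounds, and $(x_t,\ell_t)$. Write $\Delta_t$ and $Z_t$ for the deficit and the total mass in round $t$. The outcomes $(a,\cdot,\cdot)$ have total mass $w_a$, so
\[
Z_t\,\E_t[\ell_t(a_t)]\le\sum_aw_a\ell_t(a)+\Delta_t^2 .
\]
By concavity, $\phi_a(sy)\ge s\phi_a(y)$ for $s\in[0,1]$. Using also $1/(1+\gamma2^l)\ge1-\gamma2^l$ and (\ref{eq:theta}),
\[
Z_t\,\E_t[\Phi(G_{t-1})-\Phi(G_t)]\ge\sum_{a,l}\frac{\theta_{a,l}}{2^l}\,\frac{\ell_t(a)}{1+\gamma2^l}\,\phi_a(2^l)\ge\sum_aw_a\ell_t(a)-8\gamma K .
\]
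Now $Z_t\ge3/4$, and $\Phi(0)-\Phi(G_T)\le B+\min_f\sum_t\hat\ell_t(f(x_t))$. Summing over $t$ therefore gives
\begin{equation}\label{eq:learner}
\E\sum_t\ell_t(a_t)\le B+11\gamma KT+\E\min_f\sum_t\hat\ell_t(f(x_t))+\E\sum_t\frac{\Delta_t^2}{Z_t}.
\end{equation}

We next compare $\hat\ell_t$ with $\ell_t$. On the outcome $(a,l,1)$, put $s=\gamma2^l\ell_t(a)$. Then $\gamma\hat\ell_t(a)\le s/(1+s)\le\log(1+s)$. Hence, for every $a$,
\[
\E_t\big[e^{\gamma\hat\ell_t(a)}\big]\le1+\sum_l\frac{\theta_{a,l}}{2^lZ_t}\,\gamma2^l\ell_t(a)\le e^{\gamma\ell_t(a)/Z_t}.
\]
So (\ref{eq:maximal}) applies to $X_f=\gamma\sum_t\{\hat\ell_t(f(x_t))-\ell_t(f(x_t))/Z_t\}$. Since $1-Z_t=\Delta_t(1-\Delta_t)$, we also have $\ell_t(a)/Z_t\le\ell_t(a)+\Delta_t(1-\Delta_t)/Z_t$. It follows that
\[
\E\min_f\sum_t\hat\ell_t(f(x_t))\le\E\min_f\sum_t\ell_t(f(x_t))+\frac{\log N}\gamma+\E\sum_t\frac{\Delta_t(1-\Delta_t)}{Z_t}.
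\]
Insert this in (\ref{eq:learner}). In each round the two deficit terms add up to $\Delta_t/Z_t\le4\Delta_t/3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expansion}]
To avoid ties, replace the maximum in (\ref{eq:risk}) by $\beta^{-1}\log\sum_f\exp(\beta\,\cdot)$, and call the resulting risk and its minimum $\Risk_\beta$ and $\Phi_\beta$. Then $0\le\Phi_\beta-\Phi\le\beta^{-1}\log N$ everywhere. It suffices to prove the lemma for $\Phi_\beta$. Indeed, the numbers $p_{i,a}$ and $I_{i,a}$ lie in a compact set, so we may let $\beta\to\infty$ along a sequence on which they converge.

\textbf{Score equations.} Fix a minimizer $\epsilon$ of $\Risk_\beta(G,\cdot)$. For $G'\in\mathbb R^\F$, let $Q_{G'}$ be the random distribution on $\F$ with
\[
Q_{G'}(f)\propto\exp\Big[\beta\Big\{G'(f)+\sum_{i,a,k}\epsilon_{i,a,k}\xi_{i,a,k}\Ind_{z_i,a}(f)\Big\}\Big].
\]
For $j=(i,a)$, write $\F_j\equiv\{f:f(z_i)=a\}$. For $s\ge0$, define
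\[
P_j(s)\equiv\E_\xi\big[Q_{G-s\Ind_{z_i,a}}(\F_j)\big],\qquad p_j\equiv P_j(0),\qquad D_j(s)\equiv p_j-P_j(s).
\]
Then $\sum_ap_{i,a}=1$, and $D_j$ is nondecreasing with values in $[0,p_j]$.

Increasing $V_{j,k}$ by one has the same effect as subtracting $\epsilon_{j,k}\Ind_{z_i,a}$ from $G$. A Poisson variable $V$ with mean $\rho$ satisfies $\E[Vg(V)]=\rho\E[g(V+1)]$ for bounded $g$. Therefore
\begin{equation}\label{eq:poisson}
\E_\xi[\xi_{j,k}Q_G(\F_j)]=\rho_kD_j(\epsilon_{j,k}).
\end{equation}
We may differentiate under the expectation, since the derivative is dominated by $|\xi_{j,k}|$. This gives
\begin{equation}\label{eq:score}
\frac{\partial\Risk_\beta}{\partial\epsilon_{j,k}}(G,\epsilon)=\rho_kD_j(\epsilon_{j,k})-\frac{\eta u_i^2}{1+\epsilon_{j,k}} .
\end{equation}
By optimality, this derivative is at most zero if $\epsilon_{j,k}>0$, and at least zero if $\epsilon_{j,k}<Y$.

\textbf{The sum of the $I_j$.} Let
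\[
\lambda_{j,k}\equiv\frac{D_j(\epsilon_{j,k})}{p_j},\qquad I_j\equiv\sum_k\frac{\rho_kD_j(\epsilon_{j,k})^2}{p_j},
\]
with both set to zero if $p_j=0$. For $\lambda\ge0$,
\[
\log\E[e^{\lambda\xi_{j,k}}]=\rho_k(\lambda+e^{-\lambda}-1)\le\rho_k\lambda^2/2 .
\]
By independence, (\ref{eq:maximal}) applies to
\[
X_f\equiv\sum_{j,k}\Ind\{f\in\F_j\}\big(\lambda_{j,k}\xi_{j,k}-\rho_k\lambda_{j,k}^2/2\big).
\]
Together with (\ref{eq:poisson}), this yields
\[
\log N\ge\E_\xi\sum_fQ_G(f)X_f=\sum_{j,k}\rho_k\Big\{\lambda_{j,k}D_j(\epsilon_{j,k})-\frac{p_j\lambda_{j,k}^2}{2}\Big\}=\frac12\sum_jI_j .
\]

\textbf{The remainder.} Fix $j=(i,a)$ with $u_i\ge1/2$, and fix $y\in[1,Y]$. Put $\eta'\equiv\eta u_i^2$ and $d\equiv D_j(y)$, and suppose that $d\ge1/Y$. Then $\eta'/(yd)\in[\eta/(4Y),\eta Y]$, so there is a $k$ with
\[
\frac{\eta'}{yd}\le\rho_k<\frac{2\eta'}{yd}.
\]
If $\epsilon_{j,k}\ge y$, then $\rho_kD_j(\epsilon_{j,k})\ge\rho_kd\ge\eta'/y>\eta'/(1+\epsilon_{j,k})$. This makes (\ref{eq:score}) positive, which is impossible because $\epsilon_{j,k}>0$. Hence $\epsilon_{j,k}<y\le Y$, and (\ref{eq:score}) is nonnegative. It follows that $\rho_kD_j(\epsilon_{j,k})\ge\eta'/(1+y)\ge\eta'/(2y)$, and so
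\[
p_jI_j\ge\frac{\{\rho_kD_j(\epsilon_{j,k})\}^2}{\rho_k}\ge\frac{\eta'^2}{4y^2}\cdot\frac{yd}{2\eta'}=\frac{\eta'd}{8y}\ge\frac{\eta d}{32y}.
\]
Whether or not $d\ge1/Y$, we conclude that $D_j(y)\le1/Y+32yp_jI_j/\eta$.

Finally, $\epsilon$ is optimal at $G$ and feasible at $G-y\Ind_{z_i,a}$. Thus
\begin{align*}
\Phi_\beta(G)-\Phi_\beta(G-y\Ind_{z_i,a})&\ge\Risk_\beta(G,\epsilon)-\Risk_\beta(G-y\Ind_{z_i,a},\epsilon)\\
&=\int_0^yP_j(s)\,ds\ge y\{p_j-D_j(y)\}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Fix $i$ with $u_i\ge1/2$ and an action $a$. Write $p=p_{i,a}$ and $I=I_{i,a}$, and let $w_a$ be computed at $z_i$. We claim that
\begin{equation}\label{eq:pw}
p-w_a\le\frac{16}{Y}+\frac{1024\,I}{\eta}.
\end{equation}
Put $r\equiv1/Y+512I/\eta$. Since $w_a\ge0$, the claim is immediate if $p\le16/Y$ or $p\le2r$.

Otherwise, choose $l$ with $8/p\le2^l<16/p$. Then $3\le l\le L$. Lemma~\ref{lem:expansion} gives $\phi_{i,a}(2^l)/2^l\ge p-r\ge p/2$, so $\phi_{i,a}(2^l)\ge4$. By (\ref{eq:theta}), $w_a$ is then a convex combination of the slopes $\phi_{i,a}(2^{l'})/2^{l'}$ with $l'\le l$. By concavity, each of these is at least $p-r$. This proves (\ref{eq:pw}).

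Now $\Delta(G,z_i)=\sum_a(p_{i,a}-w_a)$. Summing (\ref{eq:pw}) over $a$ and $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:refit}]
Continuity holds because $\Risk$ is jointly continuous in $(u,\epsilon)$ and $\epsilon$ ranges over a compact set. For differentiability we use the theorem of \cite{Danskin67}. It states that, if the $u$-gradient of the objective is also jointly continuous and the minimizer is unique for all $u$ in an open set, then the minimum is continuously differentiable there, and its gradient is the $u$-gradient at the minimizer. When all $u_i>0$, the risk is strictly convex in $\epsilon$, so the theorem applies.

Let $G'\equiv G-y\Ind_{x,a}$, and let $\epsilon$ and $\epsilon'$ be the minimizers at $G$ and $G'$. Put $r_{i,a',k}\equiv c(\epsilon_{i,a',k})-c(\epsilon'_{i,a',k})\in[-b,b]$. Then
\begin{equation}\label{eq:danskin}
\partial_i\phi_a(y)=2\eta u_i\sum_{a',k}r_{i,a',k},
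\end{equation}
which is at most $2\eta KMb=2\delta$ in absolute value.

We now bound the excess risk of $\epsilon$ at $G'$ from both sides. Since $G'\le G$,
\[
\Risk(G',\epsilon)-\Risk(G',\epsilon')\le\Risk(G,\epsilon)-\Risk(G',\epsilon')=\phi_a(y).
\]
Write $\Risk(G',\cdot)=g+q$, where $q$ is the barrier term and $g$ is convex. Comparing $\epsilon'$ with $\epsilon'+s(\epsilon-\epsilon')$ and letting $s\downarrow0$ shows that $g(\epsilon)-g(\epsilon')\ge-\nabla q(\epsilon')\cdot(\epsilon-\epsilon')$. The excess risk is therefore at least
\[
q(\epsilon)-q(\epsilon')-\nabla q(\epsilon')\cdot(\epsilon-\epsilon')=\eta\sum_{i,a',k}u_i^2\big(r_{i,a',k}+e^{-r_{i,a',k}}-1\big).
\]
For all real $r$, we have $r+e^{-r}-1\ge r^2/(2+|r|)$. For $r\le0$ this follows from the Taylor series, and for $r\ge0$ it is equivalent to $\tanh(r/2)\le r/2$. As $2+b\le3b$, we obtain
\[
\eta\sum_{i,a',k}u_i^2r_{i,a',k}^2\le3b\,\phi_a(y).
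\]
Applying Cauchy--Schwarz to (\ref{eq:danskin}) now gives
\[
\sum_i\{\partial_i\phi_a(y)\}^2\le4\eta^2KM\sum_{i,a',k}u_i^2r_{i,a',k}^2\le12\,\delta\,\phi_a(y).\qedhere
\]
\end{proof}

\begin{lemma}[The sampling rule depends weakly on the weights]\label{lem:smooth}
Fix $G$ and $x$. The functions $u\mapsto\Delta(G,x)$ and $u\mapsto\sqrt{\nu_{G,x}(\omega)}$ are continuous on $[0,1]^n$ and continuously differentiable on $(0,1]^n$. On the latter set,
\[
\max_i|\partial_i\Delta(G,x)|\le62\,\delta,\qquad\sum_i\sum_\omega\Big\{\partial_i\sqrt{\nu_{G,x}(\omega)}\Big\}^2\lesssim\delta .
\]
\end{lemma}
\begin{proof}
Let $\nabla$ denote either a single partial derivative, in which case put $\zeta\equiv2\delta$, or the full gradient, in which case put $\zeta\equiv\sqrt{96\delta}$. In both cases, Lemma~\ref{lem:refit} shows that $\norm{\nabla\phi_a(2^l)}\le\zeta$ whenever $\phi_a(2^l)\le8$. Because $\alpha'$ vanishes outside $(2,4)$, we have $\norm{\nabla\alpha_{a,l}}\le2\zeta$ for all $a$ and $l$.

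Let $A\equiv\sqrt m$, so that
\[
A(a,l,1)=2^{-l/2}\tau_{a,l},\qquad A(a,l,0)=2^{-l/2}\tau_{a,l}\sqrt{\{\phi_a(2^l)-1\}_+},\qquad A(\emptyset)=\Delta .
\]
These functions have the stated regularity, since $\tau_{a,l}$ vanishes wherever $\phi_a(2^l)\le2$.

Fix $u$. If $\phi_a(2^l)\le2$, then $\alpha_{a,l}$ and its gradient vanish. If $\phi_a(2^l)>8$, then $\phi_a(2^{l-1})>4$, so $\tau_{a,l}$ vanishes near $u$. In either case $\nabla A(a,l,e)=0$ for $e=0,1$. In particular, an action contributes only if there is a first level $l_a$ with $\phi_a(2^{l_a})>2$.

For the remaining levels, $l\ge l_a$ and $2<\phi_a(2^l)\le8$. The product rule gives $\norm{\nabla\tau_{a,l}}\le2\zeta(l-l_a+1)$. Since $2\sqrt7+1/2\le6$,
\[
\norm{\nabla A(a,l,1)}\le2\zeta\,2^{-l/2}(l-l_a+1),\qquad\norm{\nabla A(a,l,0)}\le6\zeta\,2^{-l/2}(l-l_a+1).
\]
We have $\sum_{s\ge0}(s+1)^22^{-s}=12$, and (\ref{eq:slopes}) gives $\sum_a2^{-l_a}\le1/2$. Therefore
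\[
\sum_{\omega\ne\emptyset}\norm{\nabla A(\omega)}^2\le40\cdot12\cdot\tfrac12\,\zeta^2=240\,\zeta^2 .
\]
As $1-\Delta=\sum_{\omega\ne\emptyset}A(\omega)^2\le1$, Cauchy--Schwarz gives $\norm{\nabla\Delta}^2\le960\zeta^2$. With $\zeta=2\delta$, this is the first claim.

Finally, $\sqrt\nu=A/\norm A$ and $\norm A^2=Z\ge3/4$. The derivative of the map $A\mapsto A/\norm A$ has operator norm at most $1/\norm A$. Hence
\[
\sum_\omega\norm{\nabla\sqrt{\nu(\omega)}}^2\le\tfrac43(240+960)\zeta^2 .
\]
With $\zeta^2=96\delta$, this is the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fresh}]
Let $z_0\sim\mu$ and $u_0\sim\operatorname{Uniform}[0,1]$ be independent of each other and of everything else. The seed $S_t$ is independent of the sample, the weights and the first $t-1$ rounds. Since $\Delta\ge0$, BR gives
\begin{equation}\label{eq:ratio}
\E[\Delta(G_{t-1},x_t)]\le\kappa\,\E[\Delta(G_{t-1},z_0)].
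\end{equation}

Consider the enlarged procedure that uses the $n+1$ pairs $(z_i,u_i)$, $i=0,\ldots,n$, with the same $\eta$ and $\gamma$. Write $u=(u_0,\ldots,u_n)$, let $\Delta_u$ be its deficit function, and let $u^\circ\equiv(0,u_1,\ldots,u_n)$. At $u^\circ$, the coordinates $\epsilon_{0,a,k}$ carry no barrier. By Jensen's inequality, it is optimal to set them to zero. The enlarged procedure with weights $u^\circ$ is therefore the original procedure.

\textbf{Information about the weights.} Condition on $z_0,\ldots,z_n$ and on the seeds. A sequence of outcomes $\bar\omega=(\omega_1,\ldots,\omega_{t-1})$ then determines all contexts, losses and actions before round $t$. It also determines $G_0,\ldots,G_{t-1}$, in a way that does not involve $u$. Write $G(\bar\omega)$ for the last of these vectors. The probability of $\bar\omega$ is
\[
P_u(\bar\omega)=\prod_{s<t}\nu_{G_{s-1},x_s}(\omega_s).
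\]
Define $J_i(u)\equiv\sum_{\bar\omega}\{\partial_i\sqrt{P_u(\bar\omega)}\}^2$. Each factor is a probability distribution, so $\sum_\omega\sqrt{\nu(\omega)}\,\partial_i\sqrt{\nu(\omega)}=0$. When we apply the product rule and expand the square, the cross terms therefore vanish. By Lemma~\ref{lem:smooth}, for $u\in(0,1]^{n+1}$,
\begin{equation}\label{eq:fisher}
\sum_{i=0}^nJ_i(u)=\sum_{s<t}\sum_{\bar\omega}P_u(\bar\omega)\sum_{i=0}^n\sum_\omega\Big\{\partial_i\sqrt{\nu_{G_{s-1},x_s}(\omega)}\Big\}^2\lesssim T\delta .
\end{equation}

\textbf{Switching on the new context.} Integrating in the coordinate $u_0$ and using Cauchy--Schwarz,
\[
\sum_{\bar\omega}\Big\{\sqrt{P_u(\bar\omega)}-\sqrt{P_{u^\circ}(\bar\omega)}\Big\}^2\le\int_0^1J_0(v,u_1,\ldots,u_n)\,dv .
\]
We also have $P_{u^\circ}\le2P_u+2(\sqrt{P_u}-\sqrt{P_{u^\circ}})^2$. By Lemma~\ref{lem:smooth}, $\Delta_{u^\circ}\le\min\{1,\Delta_u+62\delta\}$. Combining these three facts,
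\begin{align*}
\sum_{\bar\omega}P_{u^\circ}(\bar\omega)\Delta_{u^\circ}(G(\bar\omega),z_0)\le{}&2\sum_{\bar\omega}P_u(\bar\omega)\Delta_u(G(\bar\omega),z_0)\\
&+124\,\delta+2\int_0^1J_0(v,u_1,\ldots,u_n)\,dv .
\end{align*}
Only the first term on the right depends on $u_0$. Multiply by $2\cdot\Ind\{u_0\ge1/2\}$ and take expectations. Because $u_0$ is uniform, the original procedure satisfies
\begin{equation}\label{eq:switch}
\E[\Delta(G_{t-1},z_0)]\le4\,\E\Big[\Ind\{u_0\ge\tfrac12\}\sum_{\bar\omega}P_u(\bar\omega)\Delta_u(G(\bar\omega),z_0)\Big]+124\,\delta+2\,\E[J_0(u)].
\end{equation}

\textbf{Symmetry.} The pairs $(z_i,u_i)$, $i=0,\ldots,n$, are i.i.d.\ and independent of the seeds, and the enlarged procedure treats them symmetrically. In each expectation on the right of (\ref{eq:switch}), we may therefore replace the index $0$ by $i$ and average over $i$. Theorem~\ref{thm:sample} holds for every $G$, so the first expectation is at most
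\[
\frac{2048\log N}{\eta(n+1)}+\frac{16K}{Y}.
\]
By (\ref{eq:fisher}) and $n\ge T$, we have $\E[J_0(u)]\lesssim T\delta/(n+1)\le\delta$. As $Y\ge T$, the result follows from (\ref{eq:ratio}).
\end{proof}

\section{Implementation through the oracle}\label{app:comp}
As in the proof of Theorem~\ref{thm:main}, we may suppose that $\kappa K\log N\le T$. Then $\eta\le1$, every $\rho_k$ is at most $Y$, and the dimension $d\equiv nKM$ of $\epsilon$ is polynomial in $T$. In round $t$, Algorithm~\ref{alg:main} needs $\Phi$ at only $KL+1$ vectors, namely $G_{t-1}$ and $G_{t-1}-2^l\Ind_{x_t,a}$ for $a\in[K]$ and $l\in[L]$.

\head{Estimating one value.} Let $G$ be one of these vectors. For given $\epsilon$ and $\xi$, one oracle call on at most $n+T$ contexts finds a maximizer $f$ in (\ref{eq:risk}). This gives an unbiased estimate of $\Risk(G,\epsilon)$. The perturbed maximum differs from $\max_fG(f)$ by at most $Y\sum_{i,a,k}|\xi_{i,a,k}|$, so the estimate has variance at most $d^2Y^3$. The same call gives an unbiased subgradient, with coordinates
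\[
\xi_{i,a,k}\Ind_{z_i,a}(f)-\frac{\eta u_i^2}{1+\epsilon_{i,a,k}} .
\]
Its expected squared norm is at most $4dY$.

We use the following standard guarantee \citep{NJLS09}. Suppose that a convex function on a compact convex set of diameter $D$ has unbiased subgradients with expected squared norm at most $\Lambda^2$. Then the average of $J$ iterates of projected stochastic subgradient descent, with step size $D/(\Lambda\sqrt J)$, has expected excess value at most $D\Lambda/\sqrt J$.

Here $D=Y\sqrt d$, so the expected excess risk is at most $2dY^{3/2}/\sqrt J$. Averaging $J$ new risk estimates at the averaged iterate gives a number $\hat\Phi(G)$ with
\[
\E\big|\hat\Phi(G)-\Phi(G)\big|\le\frac{3dY^{3/2}}{\sqrt J}.
\]
Take $J\equiv9d^2Y^3(KL)^6T^4$, so that the right-hand side equals $(KL)^{-3}T^{-2}$. Each round then uses $2J(KL+1)$ oracle calls and polynomially many other operations.

\head{Effect on the regret.} Form estimates of the $\phi_a(2^l)$ from $\hat\Phi$, clip them to $[0,2^l]$, and use them in (\ref{eq:mass}). The masses remain nonnegative. The estimated deficit $\hat\Delta$ lies in $[1-K,1]$, and the total mass is $1-\hat\Delta+\hat\Delta^2\ge3/4$.

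Let $e$ be the largest error in the estimates of the $\phi_a(2^l)$, so that $\E[e]\le2(KL)^{-2}T^{-2}$. Each $\tau_{a,l}$ is in error by at most $2Le$, and each $\theta_{a,l}$ by at most $4Le$. Each mass other than $m(\emptyset)$ is then in error by at most $5Le$. Hence $|\hat\Delta-\Delta|\le10KL^2e$ and $|\hat\Delta^2-\Delta^2|\le20K^2L^2e$. The total variation distance between the exact and approximate outcome distributions is thus $\lesssim K^2L^2e$, which has expectation $\lesssim T^{-2}$.

Run the exact and approximate procedures with the same sample, weights and seeds. As long as their outcomes agree, they have the same history and the same $G_t$, and their next outcomes can be coupled maximally. The probability that they ever disagree is therefore $\lesssim1/T$. Since $|\Reg_T|\le T$, their expected regrets differ by at most a universal constant.

\end{document}
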